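\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thr}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prp}{Proposition}
\newtheorem{dff}{Definition}
\newtheorem{fct}{Fact}
\newcommand\K{\mathbf K}
\newcommand\F{\mathbb F}
\newcommand\N{\mathbb N}
\newcommand\QD{\mathrm{QD}}
\newcommand\eps{\varepsilon}
\newcommand\step[1]{\smallskip\noindent\textit{#1}\\}

\begin{document}
\title{Estimates of Kolmogorov Complexity Give Exactly Quasi-Polynomial Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A decidable language can be recognized in randomized polynomial time, using honest adaptive queries to an arbitrary estimator of Kolmogorov complexity, if and only if it has uniform circuits of exponential size and depth $n^{O(\log n)}$. This holds for every additive error from $\omega(\log^2 m)$ to $(1/2-\eps)m$ on $m$-bit strings. The same class consists of the languages with an honest black-box reduction to breaking a hitting set generator of superlogarithmic stretch.
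\end{abstract}

\section{Introduction}

An estimate of the complexity of a string is a number close to the length of its shortest program. No algorithm produces good estimates, so an oracle that supplies them can speed up computation. The size of the speedup depends on the accuracy of the oracle, and on whether a query may depend on earlier answers.

Let $\K$ be prefix complexity. An \emph{$e$-estimator} is a function $O$ from strings to $\N$ with $|O(q)-\K(q)|\le e(\|q\|)$ for all $q$. A language $L$ \emph{reduces to $e$-estimation} if one randomized polynomial-time machine decides $L$, with error probability at most $1/3$, with every $e$-estimator as its oracle. As in \cite{SS22,AHT23}, the machine must be \emph{honest}: for some $\gamma>0$, its queries on inputs of length $n$ have length at least $n^\gamma$.

Saks and Santhanam \cite{SS22} showed that when $e(m)=\omega(\log m)$, nonadaptive reductions give no decidable language outside $\mathrm{AM}\cap\mathrm{coAM}$. Adaptive reductions give all of PSPACE, even with linear error \cite{ABKMR06,TV07}. In the setting of generators, Gutfreund and Vadhan \cite{GV08} proved that PSPACE is the limit if queries of equal length never occur at different levels of adaptivity. The power of unrestricted adaptivity was left open. We know of no earlier lower bound above PSPACE for it, and no upper bound below exponential time.

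In this paper we determine that power. Let $\QD$, for \emph{quasi-polynomial depth}, be the class of languages decided by alternating machines that use polynomial space and time $n^{O(\log n)}$.\\

\noindent\textbf{Theorem.} \textit{Let $\eps>0$, $e(m)=\omega(\log^2m)$, and $e(m)\le(1/2-\eps)m$ for large $m$. A decidable language reduces to $e$-estimation if and only if it is in $\QD$.}\\

The upper end of the range cannot be raised to $m/2+O(\log m)$, where the computable function $\lfloor\|q\|/2\rfloor$ is already an estimator. The class $\QD$ contains deterministic time $n^{O(\log n)}$ and lies in space $n^{O(\log n)}$. So neither of the two obvious candidates is likely to be the answer.\\

\noindent\textbf{Corollary.} \textit{For such $e$, if every decidable language that reduces to $e$-estimation is in $\mathrm{PSPACE}$, then $\mathrm{DTIME}(2^{O(n)})\subseteq\mathrm{DSPACE}(2^{O(\sqrt n)})$. If all of $\mathrm{EXP}$ reduces to $e$-estimation, then $\mathrm{EXP}\subseteq\mathrm{DSPACE}(n^{O(\log n)})$.}\\

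The upper bound uses a weighted marking game resembling the one that Epstein \cite{Epstein21} used to study outliers. There Alice raises weights on strings, Bob marks a set of small total cost, and the marked strings are simple because Bob's strategy is computable. Here Alice's weights are the probabilities with which a reduction asks its queries, and Bob's marks replace the oracle. The new difficulty is that each mark changes the later queries. We give Bob a strategy that copes with this in $n^{O(\log n)}$ parallel steps. The lower bound is a reduction that crosses that many steps of a computation while executing only polynomially many.

\subsection{Generators}

A \emph{generator} is a family of maps $G_m:\{0,1\}^{s(m)}\to\{0,1\}^m$. A set \emph{breaks} $G$ if, at every length $m\geq m_0$, it contains the range of $G_m$ and at most half of all strings. Here $m_0$ is fixed so that $s(m)<m$ from $m_0$ on. A language \emph{reduces to breaking} $G$ if one honest randomized polynomial-time machine decides it with every such set as its oracle.\\

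\noindent\textbf{Theorem.} \textit{If $L$ reduces to breaking a generator with $m-s(m)=\omega(\log m)$, then $L\in\QD$. Conversely, for every $\eps\in(0,1)$, each $L\in\QD$ reduces to breaking an exponential-time computable generator with $s(m)=\lfloor\eps m\rfloor$.}

\section{Related Work}

Efficient reductions to the random strings were studied in \cite{ABKMR06}. For the exact set of random strings, the decidable languages that are polynomial-time reducible for every universal prefix machine include $\mathrm{EXP}^{\mathrm{NP}}$ \cite{Hirahara20} and lie in EXPSPACE \cite{AFG13}. Recent work on the exact oracle can be found in \cite{Milovanov26}. The hardness proof of \cite{Hirahara20} needs logarithmic accuracy, which an estimator in our range does not have.

Nonadaptive reductions to estimators and to generators are limited in \cite{GV08,HW20,SS22}. Honest randomized many-one reductions to an approximate version of the random strings characterize non-interactive statistical zero knowledge \cite{AHT23}. Answering a query according to how often it is asked is the method of \cite{GV08,SS22}, and repeated collection of frequent queries goes back to \cite{IR89}. From \cite{SS22} we also take the device of examining the first input on which a simulation fails.

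The marking game was introduced in \cite{Shen12} to prove a theorem of Epstein and Levin \cite{EL11}. Costs on the vertices were added in \cite{Epstein21}. Our Bob marks at a threshold, where theirs marks at random.

Learning a sequence of polynomials one after another from a distinguisher is due to \cite{IW01,TV07}, and was extended to layered circuits in \cite{CT21}. Checking a table by low-degree tests and partial sums is due to \cite{LFKN92,BFL91}. Sections \ref{sec:helper} and \ref{sec:finger} adapt these methods. Recovering a string from logarithmically many inner products follows \cite{Hirahara20}. The new arguments are Lemma \ref{lmm:game} and the proof of Theorem \ref{thr:lower}.

\section{Conventions}

Logarithms are binary, and $\|x\|$ is the length of $x$. We use the following standard properties of $\K$ \cite{LV08}. First, $\sum_q2^{-\K(q)}\le1$. Second, fewer than $2^k$ strings have $\K(q)<k$. Third, if $f\geq 0$ is computable and has a finite sum, then $\K(z)\le-\log f(z)+O(1)$. The complexity of a function on a finite set is that of its table of values.

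Throughout, $x$ is the input and $n=\|x\|$ is sufficiently large. Smaller inputs are handled by table lookup. An event holds \emph{with high probability} if it fails with probability at most $2^{-n}$. We assume that a reduction respects its time bound and is honest whatever answers it receives, since it can be stopped otherwise.

\section{Quasi-Polynomial Depth}

By Ruzzo's theorem \cite{Ruzzo81}, $\QD$ is also the class of languages with uniform circuits of size $2^{n^{O(1)}}$ and depth $n^{O(\log n)}$. Our proofs use only the definition by alternating machines.

\begin{prp}\label{prp:class}
$\QD$ contains $\mathrm{PSPACE}$ and $\mathrm{DTIME}(n^{O(\log n)})$. It is contained in $\mathrm{EXP}$ and in $\mathrm{DSPACE}(n^{O(\log n)})$.
\end{prp}
\begin{proof}
An alternating machine verifies a cell of a deterministic computation of length $t$ by guessing the three cells above it and universally checking one. This takes time $O(t\log t)$ and space $O(\log t)$. The other inclusions are the simulations of \cite{CKS81}.
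\end{proof}

A \emph{table} is a function whose arguments and values have polynomial length.

\begin{lmm}\label{lmm:tables}
Suppose each $x$ determines a sequence of $n^{O(\log n)}$ tables, with labels of polynomial length, the last of which holds $L(x)$. Suppose one polynomial-space machine, given $x$, a label and an argument, computes that entry using oracle access to earlier tables. Then $L\in\QD$.
\end{lmm}
\begin{proof}
To verify a claimed entry, an alternating machine bisects the computation that produces it. It guesses the middle configuration and universally picks one half. After polynomial time a single step remains. An ordinary step is checked directly. An oracle step is a claim about an earlier table, and the machine discards everything else and continues with that claim. Each path meets each table at most once.
\end{proof}

\section{Games}

Let $X$ be a finite set with positive rational costs $W(u)$, and write $W(Y)=\sum_{u\in Y}W(u)$. Alice holds a \emph{$d$-query procedure}. It tosses coins and asks adaptively about at most $d$ elements of $X$, learning for each whether it is marked. Bob knows the procedure but not its coins. He chooses a \emph{marking}, which is a family of sets $S_\omega\subseteq X$ indexed by a uniformly random seed $\omega$. The \emph{cost} of the marking is $\max_\omega W(S_\omega)$, and its \emph{span} is $W(\bigcup_\omega S_\omega)$.

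\begin{dff}
A marking is \emph{$(\lambda,\beta)$-safe} if for every fixed $Y\subseteq X$, the procedure run on $S_\omega$ asks about an element of $Y\setminus S_\omega$ with probability at most $W(Y)/\lambda+\beta$. The probability is over the coins and the seed.
\end{dff}

A safe marking hides every cheap set $Y$, because adding $Y$ to the marks rarely changes the run. Treating the queries one at a time would multiply the cost by a polynomial at each query. Instead we split the procedure in half, and after each split we recover the loss by playing polynomially many rounds.

\begin{lmm}\label{lmm:game}
Let $d=2^h\ge2$ and $\lambda>0$. Against every $d$-query procedure, Bob has a $(\lambda,1/16)$-safe marking of cost at most $3d\lambda$ and span at most $(200d^2)^h\lambda$.
\end{lmm}
\begin{proof}
Put $\eta=1/(16d)$, $T=2^{11}d^2$ and $\beta_i=(2^i-1)\eta$. We show by induction on $i\le h$ that, for every $\lambda$, every $2^i$-query procedure has a $(\lambda,\beta_i)$-safe marking of cost at most $3d\lambda$ and span at most $(200d^2)^i\lambda$. Its seed has length $(2^i-1)\log T$.

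For $i=0$, mark $u$ if it is asked with probability greater than $W(u)/\lambda$. This set costs at most $\lambda$ and is $(\lambda,0)$-safe.

Now assume the claim for $i<h$. Put $\mu=4\lambda/T$ and $\mu'=48d^2\mu$.

\step{1. Joining two halves.}
Let $N$ be any $2^{i+1}$-query procedure. Let $N'$ be $N$ stopped after $2^i$ queries, and let $S'$ be its marking for the parameter $\mu'$, with seed $\omega'$.

Define a $2^i$-query procedure $N''$ whose coins are those of $N$ together with $\omega'$. It runs $N$ and answers the first $2^i$ queries itself, according to $S'_{\omega'}$. It answers a later query with ``marked'' if the element is in $S'_{\omega'}$, and otherwise passes it on. Let $S''$ be the marking of $N''$ for the parameter $\mu$, with an independent seed $\omega''$. Since $\omega'$ is among the coins of $N''$, the set $S''_{\omega''}$ does not depend on $\omega'$.

Fix $Y$ and consider two events:
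\begin{itemize}
\item $N'$ on $S'$ asks about an element of $(Y\cup S'')\setminus S'$;
\item $N''$ on $S''$ asks about an element of $Y\setminus S''$.
\end{itemize}
If neither occurs, the run of $N$ on $S'\cup S''$ is the run simulated by $N''$, and it asks about no unmarked element of $Y$. Conditioning on $\omega''$, the first event has probability at most
\[
\frac{W(Y)+3d\mu}{\mu'}+\beta_i\le\frac{W(Y)}\mu+\eta+\beta_i.
\]
The second has probability at most $W(Y)/\mu+\beta_i$. So $S'\cup S''$ is $(\mu/2,\beta_{i+1})$-safe for $N$. Its cost is at most $3d\cdot49d^2\mu\le d\lambda$, and its span is at most $49d^2\mu(200d^2)^i$.

\step{2. Playing $T$ rounds.}
Let $M$ be the given $2^{i+1}$-query procedure, and start with $H_1=\emptyset$. In round $t$, let $M_t$ be $M$ with all queries in $H_t$ answered ``marked'' without being asked. Let $R_t$ be the marking of $M_t$ from Step 1, and let $S_t=H_t\cup R_t$.

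Let $p_t(u)$ be the probability, over the coins and the seed of $R_t$, that $M$ on $S_t$ asks about $u$ and $u\notin S_t$. Alice raises the weight of $u$ by $p_t(u)$. Bob permanently marks the heavy elements:
\[
H_{t+1}=\Big\{u:\ p_1(u)+\dots+p_t(u)>\frac{T\,W(u)}{2\lambda}\Big\}.
\]
The sets $H_t$ increase and do not depend on any seed. Bob's final marking is $S_t$ for a uniformly random $t\le T$.

\step{3. Cost and span.}
Since $\sum_up_t(u)\le d$, we have $W(H_{T+1})\le2d\lambda$. So the cost is at most $3d\lambda$. The span is at most
\[
2d\lambda+T\cdot49d^2\mu(200d^2)^i\le(200d^2)^{i+1}\lambda.
\]

\step{4. Safety.}
Fix $Y$ and let $Y_t=Y\cap(H_{t+1}\setminus H_t)$. An unmarked element of $Y$ in round $t$ lies in $Y_t$ or outside $H_{t+1}$. By the safety of $R_t$, such an element is asked about with probability at most
\[
\frac{2W(Y_t)}\mu+\beta_{i+1}+\sum_{u\in Y\setminus H_{t+1}}p_t(u).
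\]
The sets $Y_t$ are disjoint. For each $u$, the rounds with $u\notin H_{t+1}$ form an initial segment, over which $p_t(u)$ sums to at most $TW(u)/(2\lambda)$. The average over $t$ is therefore at most
\[
\frac{2W(Y)}{T\mu}+\beta_{i+1}+\frac{W(Y)}{2\lambda}=\frac{W(Y)}\lambda+\beta_{i+1}.
\]
This completes the induction, and $\beta_h<1/16$.
\end{proof}

\subsection{Computing the Marks}

\begin{lmm}\label{lmm:compute}
Suppose the procedure runs in polynomial time given $x$, and $d$ is polynomially bounded. Suppose $X$ is a set of strings of polynomial length, and $X$, $W$, $d$, $\lambda$ are computable in polynomial time. Then the set of $x$ for which the procedure accepts with probability greater than $1/2$, on the marking of Lemma \ref{lmm:game}, is in $\QD$.
\end{lmm}
\begin{proof}
The recursion has depth $h=O(\log n)$, and each call makes $2T$ calls. So there are $n^{O(\log n)}$ calls, each labelled by its position. For each call we keep tables for $p_t$, for $H_t$, and for the relation $u\in S_\omega$, in the order in which the proof defines them.

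The coins of the procedure in any call are the original coins and at most $h$ seeds, so they have polynomial length. That procedure arises from the original one by at most $2h$ of the modifications in the proof. Each modification only looks up earlier tables. Hence it runs in polynomial time given those tables. Every table entry, and the final acceptance probability, can then be computed in polynomial space by summing over coins and seeds. Lemma \ref{lmm:tables} applies.
\end{proof}

\subsection{Marks as Estimates}

\begin{thr}\label{thr:upper}
Suppose a decidable language $L$ reduces to $e$-estimation. If $e(m)=\omega(\log^2m)$, then $L\in\QD$. If $e(m)=\omega(\log m)$, then $L\in\mathrm{EXP}$.
\end{thr}
\begin{proof}
Let the reduction $M$ have time bound $\tau=\tau(n)$ and honesty exponent $\gamma$, which we take to be rational. Put
\[
X=\{(q,k):n^\gamma\le\|q\|\le\tau,\ 0\le k<3\tau\},
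\]
with $W(q,k)=2^{-k}$. The set $Z=\{(q,k)\in X:\K(q)\le k\}$ has $W(Z)\le2$. It contains a pair for each $q$ in this range of lengths.

Define a procedure $M^*$ that runs $M$. When $M$ asks $q$, it asks about $(q,0),(q,1),\dots$ and returns the first marked $k$, or $3\tau$ if there is none. Let $d$ be the least power of two with $d\ge3\tau^2$, and apply Lemma \ref{lmm:game} with $\lambda=32$. Let $L'$ be the language given by Lemma \ref{lmm:compute}. We show that $L'$ and $L$ agree at all large lengths.

Suppose they differ at length $n$, and let $x$ be the first input of that length where they do. Both languages are decidable, so $x$ and its marking are computable from $n$. The span is at most a computable bound $\Lambda_n=2^{O(\log^2n)}$. Give the triple $(n,q,k)$ the value $2^{-k}/(n^2\Lambda_n)$ if such an $x$ exists and $(q,k)$ lies in one of its sets $S_\omega$, and the value $0$ otherwise. This function is computable and has a finite sum. Therefore
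\begin{equation}\label{eq:simple}
(q,k)\in S_\omega\ \Longrightarrow\ \K(q)\le k+O(\log^2n).
\end{equation}

For each seed $\omega$, put $O_\omega(q)=\min\{k:(q,k)\in S_\omega\cup Z\}$ when $n^\gamma\le\|q\|\le\tau$, and $O_\omega(q)=\K(q)$ otherwise. By (\ref{eq:simple}), on the first range of lengths
\[
\K(q)-O(\log^2n)\le O_\omega(q)\le\K(q).
\]
Since $\|q\|\ge n^\gamma$ there, $O_\omega$ is an $e$-estimator once $n$ is large. So $M^*$ on $S_\omega\cup Z$ outputs $L(x)$ with probability at least $2/3$.

The runs on $S_\omega$ and on $S_\omega\cup Z$ coincide unless the former asks about an element of $Z\setminus S_\omega$. By safety, this has probability at most $2/32+1/16=1/8$. Thus $M^*$ on the marking is correct with probability at least $2/3-1/8>1/2$. This gives $L'(x)=L(x)$, a contradiction.

For the second statement, use Step 2 of Lemma \ref{lmm:game} alone, with $R_t=\emptyset$ and $T=2^{3\tau+1}\lambda$. Each $u$ receives total weight at most $TW(u)/(2\lambda)+1\le TW(u)/\lambda$. So the marking is $(\lambda,0)$-safe. It has span at most $2d\lambda$ and is computable in exponential time. The argument above then holds with $O(\log n)$ in (\ref{eq:simple}).
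\end{proof}

\section{Helper Lemmas}\label{sec:helper}

For the lower bound we need only a weak oracle.

\begin{dff}
A set $S$ is an \emph{$\eps$-detector at length $m$} if it contains at most half of the $m$-bit strings, and contains every $m$-bit string $q$ with $\K(q)\le\eps m$.
\end{dff}

From here on $\eps\in(0,1)$ is fixed and $S$ is an $\eps$-detector at all lengths $m\ge n$. Algorithms and circuits have oracle access to $S$. A circuit \emph{computes} a polynomial if it is correct at every point. Degrees are total degrees.

We use four published results. Randomized algorithms in their conclusions are turned into circuits by amplifying and then fixing the coins at random. The error probability in each can be made $2^{-n^{c}}$ for any constant $c$.

\begin{fct}[Low-degree testing and self-correction \cite{RS96,FS95}]\label{fct:test}
Let $|\F|\ge n\delta$. Given a circuit for a function $\F^\nu\to\F$ and a degree bound $\delta$, a randomized algorithm either rejects or outputs a circuit, in time polynomial in $n$, $|\F|$ and the size of the given circuit. With high probability, any circuit it outputs computes a polynomial of degree at most $\delta$. If the input computes such a polynomial, then with high probability the output computes the same one.
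\end{fct}

We call this \emph{certifying} the circuit.

\begin{fct}[List decoding \cite{STV01}]\label{fct:stv}
There is a constant $c_0$ with the following property. Given access to $f:\F^\nu\to\F$ and $\theta>c_0\sqrt{\delta/|\F|}$, a randomized algorithm outputs a list of circuits with $f$-gates, in time polynomial in $n,\nu,\delta,\log|\F|,1/\theta$. With high probability, every polynomial of degree at most $\delta$ that agrees with $f$ on a $\theta$ fraction of the points is computed by one of them.
\end{fct}

\begin{fct}[Designs \cite{NW94}]\label{fct:design}
For $\log m\le l\le m$, one can construct in time polynomial in $m$ sets $I_1,\dots,I_m$ of size $l$, in a universe of size $O(l^2)$, with pairwise intersections of size at most $\log m$.
\end{fct}

\begin{fct}[Inner products \cite{GL89}]\label{fct:gl}
Given a randomized predictor $\pi:\{0,1\}^\ell\to\{0,1\}$ and $\theta>0$, a randomized algorithm outputs a list in time polynomial in $n,\ell,1/\theta$. If $\mathbb E\,(-1)^{\pi(z)+\langle z,\varphi\rangle}\ge\theta$ for uniform $z$, then with high probability the list contains $\varphi$.
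\end{fct}

The next lemma is the reconstruction of \cite{NW94,IW01,TV07}. We need the additional observation that the points it inspects do not depend on $S$ or on the polynomial. Let $\nu\ge n$ be polynomially bounded, let $m=\nu^3$, and let $\F$ be the smallest field of characteristic two with $|\F|\ge m^8$.

\begin{lmm}\label{lmm:learn}
There are a list $Q(\rho)$ of points of $\F^\nu$, computable in polynomial time from a polynomial-length string $\rho$ without the oracle, and a polynomial-time algorithm $\mathrm{Learn}(\rho,\varphi)$ with the following property. Let $P$ be a polynomial in $\nu$ variables, of degree at most $\nu$, with $\K(P)\le2n$. With high probability over $\rho$, if $\varphi$ lists the values of $P$ on $Q(\rho)$, then $\mathrm{Learn}(\rho,\varphi)$ is a circuit computing $P$.
\end{lmm}
\begin{proof}
Identify field elements with bit strings. Let $f(p,y)=\langle P(p),y\rangle$, a Boolean function of $l=(\nu+1)\log|\F|$ bits. With the design of Fact \ref{fct:design}, every string $f(z|_{I_1})\cdots f(z|_{I_m})$ has complexity at most $2n+O(l^2)\le\eps m$. So it lies in $S$.

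Choose at random an index $i$, the bits of $z$ outside $I_i$, and bits $c_i,\dots,c_m$. On input $w$, set $z|_{I_i}=w$ and test whether
\[
f(z|_{I_1})\cdots f(z|_{I_{i-1}})\,c_i\cdots c_m\in S.
\]
Output $c_i$ if so and $1-c_i$ otherwise. This circuit needs at most $m^2$ stored values of $f$, at places fixed by the random choices. By the hybrid argument, its expected agreement with $f$ is at least $1/2+1/(2m)$. So with probability at least $1/(2m)$ the agreement is at least $1/2+1/(4m)$. We make polynomially many trials, so that one succeeds with high probability.

In a successful trial, at least a $1/(4m)$ fraction of the points $p$ have agreement at least $1/2+1/(8m)$ over $y$. For each $p$, Parseval's identity shows that at most $16m^2$ field elements $v$ have $\langle v,y\rangle$ agreeing this well with the circuit. They can be listed by exhaustive search. Hence for some $j\le16m^2$, the function sending $p$ to the $j$th such element agrees with $P$ on a $1/(64m^3)$ fraction of the points.

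Apply Fact \ref{fct:stv} for every trial and every $j$, and certify all resulting circuits with degree bound $\nu$. One of the survivors computes $P$. Select it by comparing with $P$ at $3n$ further random points. The string $\rho$ consists of all the coins used. The list $Q(\rho)$ consists of these $3n$ points and the points needed for the stored values.
\end{proof}

\section{Fingerprints}\label{sec:finger}

Fix $L\in\QD$ and put $a=\lceil\log n\rceil$. Take an alternating polynomial-space machine for $L$ that halts within $D=2^{ca^2}$ steps, where $c$ is a constant integer. We may assume each configuration has two successors, a halting one being its own successor. Strings that are not configurations count as rejecting.

Let $v_0(u)$ be $1$ if $u$ is accepting and $0$ otherwise. Let $v_s(u)$ be the OR or the AND of $v_{s-1}$ at the successors of $u$, according to the type of $u$. Then $L(x)$ is $v_D$ at the initial configuration.

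Encode pairs $w=(s,u)$ by $b$ bits, with $b$ polynomial in $n$. For $-1\le t\le D$, let $Y_t(s,u)=v_s(u)$ if $s\le t$, and $0$ otherwise. Let $\hat Y_t$ be the multilinear extension of $Y_t$. For $0\le t\le D$, define an operator on functions $Y:\{0,1\}^b\to\F$ by
\[
(\Gamma_tY)(w)=e_0+e_1\big(Y(w')+Y(w'')\big)+e_2Y(w')Y(w'').
\]
The bits $e_i$ and the indices $w',w''$ are computed from $x,t,w$ in polynomial time, as follows. For $s=0$ the value is $v_0(u)$, and for $s>t$ it is $0$. For $1\le s\le t$ it is $y+y'+yy'$ or $yy'$, where $y,y'$ are the values of $Y$ in row $s-1$ at the successors of $u$. By induction on the rows,
\begin{equation}\label{eq:fix}
\Gamma_tY_{t-1}=Y_t,\qquad \Gamma_tY=Y\iff Y=Y_t.
\end{equation}

We write $\Gamma_t$ as a chain of polynomials. Take a Boolean circuit that computes $e_0,e_1,e_2,w',w''$ from $w$, and let $\xi$ be a tuple of variables for its gates. Let $\Delta(w,\xi)$ be the product, over the gates, of constant-degree polynomials that test each gate. On Boolean inputs, $\Delta$ is $1$ if $\xi$ lists the correct gate values and $0$ otherwise. For a polynomial $G$ in $b$ variables of degree at most $b$, put
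\begin{multline*}
P_0(p,w,\xi)=\prod_{i\le b}(1+p_i+w_i)\cdot\Delta(w,\xi)\\
\cdot\big(e_0+e_1(G(w')+G(w''))+e_2G(w')G(w'')\big),
\end{multline*}
where $e_i,w',w''$ are read from $\xi$. Sum out the variables of $(w,\xi)$ one at a time:
\begin{equation}\label{eq:chain}
P_i(z)=P_{i-1}(z,0)+P_{i-1}(z,1).
\end{equation}
The last polynomial is the multilinear extension of $\Gamma_t$ applied to $G|_{\{0,1\}^b}$.

Choose a polynomial $\nu\ge n$ that bounds the number of variables and the degree of all these polynomials. It does not depend on $\F$. Take $\F$ as in Lemma \ref{lmm:learn}, and add dummy variables where needed.

Consider the polynomials $\hat Y_s$, together with the $P_i$ that arise from some $t$ and some $G=\hat Y_s$. There are $2^{O(\log^2n)}$ of them, each of complexity at most $n+O(\log^2n)\le2n$. So with probability $1-o(1)$, a random $\rho$ makes Lemma \ref{lmm:learn} succeed for all of them. Fix such a $\rho$.

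\begin{dff}
The \emph{fingerprint} $\varphi_t$ is the list of values of $\hat Y_t$ on $Q(\rho)$. It is a bit string of polynomial length $\ell$, computable from $x,\rho,t$ without the oracle.
\end{dff}

\begin{lmm}\label{lmm:finger}
The following can be done in randomized polynomial time, with high probability.
\begin{enumerate}
\item Compute $\varphi_0$, compute $\varphi_t$ from $t$ and $\varphi_{t-1}$, and compute $L(x)$ from $\varphi_D$.
\item Given $t$ and any string $\varphi$, either output $\varphi_t$ or reject, without rejecting when $\varphi=\varphi_t$.
\end{enumerate}
\end{lmm}
\begin{proof}
Suppose we have a circuit computing some $G$ of degree at most $b$. It gives a circuit for $P_0$. For each $i$ in turn, use (\ref{eq:chain}) and the previous circuit to evaluate $P_i$ on $Q(\rho)$. Run Learn, set the dummy variables to zero, and certify the result with degree bound $\nu$. Then test (\ref{eq:chain}) at $2n$ random points. Reject if any test fails. The circuits do not grow, since Learn has a fixed time bound.

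Both sides of each test have degree at most $\nu$. So with high probability, if we do not reject, every circuit computes the true $P_i$. If $G$ is one of the $\hat Y_s$, then by the choice of $\rho$ we do not reject.

For part 1, start from $G=\hat Y_{-1}=0$, or from the circuit $\mathrm{Learn}(\rho,\varphi_{t-1})$. By (\ref{eq:fix}) the chain ends in $\hat Y_t$, which we evaluate on $Q(\rho)$. The bit $L(x)$ is a value of $\mathrm{Learn}(\rho,\varphi_D)$.

For part 2, set the dummy variables of $\mathrm{Learn}(\rho,\varphi)$ to zero and certify it with degree bound $b$, obtaining $G$. Run the chain, and test at $2n$ random points that its last polynomial equals $G$. If they are equal, then $G$ is multilinear and $G|_{\{0,1\}^b}$ is a fixed point of $\Gamma_t$. So $G=\hat Y_t$ by (\ref{eq:fix}), and we output its values on $Q(\rho)$. When $\varphi=\varphi_t$, all the tests pass.
\end{proof}

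\section{Skipping Ahead}

Lemma \ref{lmm:finger} advances one step at a time, which would take time $D$. We now use the detector to skip steps. Put
\[
j=\lceil5a/\eps\rceil,\qquad B=n+\|\rho\|+j\ell+2ca^2+2.
\]
A \emph{schedule} is a sequence $\sigma=(t_1,\dots,t_i)$ of times, with $i\le B$. Define
\[
p(\sigma)=\Pr\big[(A\varphi_{t_1})\cdots(A\varphi_{t_i})\,u\in S\big].
\]
Here $A$ is a uniformly random $j\times\ell$ matrix over the two-element field, and $u$ is a uniformly random string of length $j(B-i)$. Call $\sigma$ \emph{light} if $p(\sigma)\le1/2+i/(4B)$. The empty schedule is light.

\begin{lmm}\label{lmm:read}
There is a randomized polynomial-time algorithm $\mathrm{Read}(\sigma,t)$ with the following property. It is given a light schedule $\sigma$ of length less than $B$, the fingerprints of its entries, and a time $t$. It either outputs a string or fails. With high probability, any output equals $\varphi_t$, and it fails only if the extended schedule $\sigma t$ is light.
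\end{lmm}
\begin{proof}
Let $J(A,v,u)$ indicate that $(A\varphi_{t_1})\cdots(A\varphi_{t_i})\,v\,u\in S$, where $v$ has $j$ bits and $u$ completes the length to $jB$. For $y\in\{0,1\}^j$ put
\[
C_y=\mathbb E_{A,v,u}\big[J(A,v,u)\,(-1)^{\langle y,v\rangle+\langle y,A\varphi_t\rangle}\big].
\]
Then $\sum_yC_y=p(\sigma t)$ and $C_0=p(\sigma)$. If $\sigma t$ is not light, some $y\ne0$ therefore has $C_y>2^{-j}/(4B)$. This bound is inverse polynomial.

For each $y\ne0$, define a predictor. On input $z$, it chooses $A$ uniformly subject to $y^{\mathsf T}A=z$, and chooses $v,u$ uniformly. It outputs $\langle y,v\rangle$ if $J(A,v,u)=1$, and a random bit otherwise. For uniform $z$ the matrix $A$ is uniform, and the correlation of the predictor with $\langle z,\varphi_t\rangle$ is $C_y$.

Apply Fact \ref{fct:gl} to each of these polynomially many predictors. Pass every listed string to part 2 of Lemma \ref{lmm:finger}, and fail if all are rejected.
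\end{proof}

\begin{thr}\label{thr:lower}
For every $L\in\QD$ and $\eps\in(0,1)$ there is a randomized polynomial-time machine, with all queries of length at least $n$, that computes $L(x)$ with probability at least $2/3$ whenever its oracle is an $\eps$-detector at all lengths $m\ge n$.
\end{thr}

\noindent\textit{Informal Proof.} We cross $[0,D]$ by recursive halving, and skip an interval whenever its right endpoint can be read. When it cannot, we do the work, but we may then append that endpoint to the schedule and keep it light. A light schedule of length $B$ cannot have a short description, since the strings it generates would all be detected. So if we keep the description short, the schedule stays short. A short schedule forces the recursion to skip almost everything.

\begin{proof}
Choose $\rho$ at random and compute $\varphi_0$. The algorithm below makes at most $2D$ calls. So with probability $1-o(1)$, the string $\rho$ is good and no use of Lemma \ref{lmm:finger} or Lemma \ref{lmm:read} errs. We assume this, and stop the algorithm at the polynomial time bound obtained in Step 4.

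\step{1. The recursion.}
The dyadic subintervals of $[0,D]$ of length at least one form a binary tree of height $ca^2$. A call $\mathrm{Cross}(I,\sigma)$ receives an interval $I=[l,r]$ of this tree and a schedule $\sigma$. The fingerprints of $l$ and of the entries of $\sigma$ are already known. The call computes $\varphi_r$, and returns a schedule $\tau(I)$ and an integer gain $g(I)\ge0$.
\begin{enumerate}
\item If $\mathrm{Read}(\sigma,r)$ succeeds, return the empty schedule and gain $0$. Otherwise call $I$ \emph{blocked} and continue.
\item If $r=l+1$, compute $\varphi_r$ by Lemma \ref{lmm:finger}. Return $(r)$ and gain $a$.
\item Otherwise let $I_0,I_1$ be the halves of $I$. Run $\mathrm{Cross}(I_0,\sigma)$ and then $\mathrm{Cross}(I_1,\sigma\tau(I_0))$, which yields $\varphi_r$. Put $g=g(I_0)+g(I_1)-1$. If $g>a$, return $\tau(I_0)\tau(I_1)$ and gain $g$. If not, return $(r)$ and gain $a$.
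\end{enumerate}
We run Cross on $[0,D]$ with the empty schedule, and obtain $L(x)$ from $\varphi_D$.

\step{2. Schedules have short descriptions.}
To each nonempty $\tau(I)$ attach a subtree $\mathcal T(I)$ rooted at $I$. It is the single node $I$ when $(r)$ is returned with gain $a$. Otherwise it consists of $I$ and the subtrees attached to its halves. The right endpoints of its leaves, from left to right, are the entries of $\tau(I)$. By induction,
\begin{equation}\label{eq:gain}
g(I)=a|\tau(I)|-\#\{\text{internal nodes of }\mathcal T(I)\}.
\end{equation}
Since $g(I)\ge0$, the subtree has at most $(a+1)|\tau(I)|$ nodes.

Consider any call $\mathrm{Cross}(I,\sigma)$ with $I=[l,r]$. The schedule $\sigma$ is the concatenation of the $\tau(I')$, where $I'$ runs over the left siblings of $I$ and of its ancestors. So $\sigma r$ is determined by the tree formed from these $\mathcal T(I')$ and the path from the root to $I$. That tree has at most $ca^2+1+(a+1)|\sigma|$ nodes. It is described by two bits per node, saying which children are present.

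\step{3. Schedules stay short and light.}
We show, by induction along the execution, that every schedule passed to a call is light and has length less than $B$. The same holds for $\sigma\tau(I)$ when a call returns.

Each nonempty schedule of either kind has the form $\sigma'r'$, where an earlier or current call with schedule $\sigma'$ and right endpoint $r'$ was blocked. By the induction hypothesis and Lemma \ref{lmm:read}, $\sigma'r'$ is light and has length at most $B$.

Suppose its length is $B$. Every string in the definition of $p(\sigma'r')$ is then computable from $x$, $\rho$, $A$ and the tree of Step 2. Its complexity is at most
\begin{multline*}
n+\|\rho\|+j\ell+2\big(ca^2+1+(a+1)B\big)+O(\log n)\\
\le(2a+4)B\le5aB\le\eps jB.
\end{multline*}
These strings have length $jB$, so they all lie in $S$, and $p(\sigma'r')=1$. But lightness gives $p(\sigma'r')\le3/4$. Hence the length is less than $B$.

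\step{4. Few intervals are blocked.}
By Step 3 and (\ref{eq:gain}), $g([0,D])\le aB$. Every blocked interval has $g(I)\ge a$. If it is not a leaf, then
\[
g(I_0)+g(I_1)\le g(I)+1\le(1+1/a)\,g(I).
\]
So the gains of the calls at depth $i$ sum to at most $(1+1/a)^iaB$. The number of blocked intervals at that depth is at most
\[
(1+1/a)^{ca^2}B\le\exp(ca)\,B=n^{O(1)}.
\]
Only blocked intervals make further calls, so the total number of calls is polynomial. All queries have length $\nu^3$ or $jB$, and both are at least $n$.
\end{proof}

\begin{cor}\label{cor:main}
Let $\eps>0$, $e(m)=\omega(\log^2m)$, and $e(m)\le(1/2-\eps)m$ for large $m$. A decidable language reduces to $e$-estimation if and only if it is in $\QD$.
\end{cor}
\begin{proof}
One direction is Theorem \ref{thr:upper}. For the other, let $O$ be an $e$-estimator and put $S=\{q:O(q)\le(1-\eps)\|q\|/2\}$. At every large length $m$, this set contains all $q$ with $\K(q)\le\eps m/2$. Its members have $\K(q)\le(1-3\eps/2)m<m-1$. So it is an $\eps/2$-detector, and Theorem \ref{thr:lower} applies.
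\end{proof}

\begin{cor}
For such $e$, if every decidable language that reduces to $e$-estimation is in $\mathrm{PSPACE}$, then $\mathrm{DTIME}(2^{O(n)})\subseteq\mathrm{DSPACE}(2^{O(\sqrt n)})$. If all of $\mathrm{EXP}$ reduces to $e$-estimation, then $\mathrm{EXP}\subseteq\mathrm{DSPACE}(n^{O(\log n)})$.
\end{cor}
\begin{proof}
Combine Corollary \ref{cor:main} with Proposition \ref{prp:class}. For the first statement, pad inputs to length $2^{\lceil\sqrt n\rceil}$.
\end{proof}

\section{Breaking Generators}

For generators the marks do not have to be simple. So only the cost of the marking matters, and its span does not.

\begin{thr}\label{thr:gen}
If $L$ reduces to breaking a generator with $m-s(m)=\omega(\log m)$, then $L\in\QD$. Conversely, for every $\eps\in(0,1)$, each $L\in\QD$ reduces to breaking a generator with $s(m)=\lfloor\eps m\rfloor$ that is computable in time $2^{m^{O(1)}}$.
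\end{thr}
\begin{proof}
Let the reduction have time bound $\tau$ and rational honesty exponent $\gamma$. Let $X$ be the strings with lengths between $n^\gamma$ and $\tau$, and put $W(q)=2^{-\|q\|}$. The part $Z$ of the range of $G$ that lies in $X$ has $W(Z)=n^{-\omega(1)}$.

Apply Lemma \ref{lmm:game} to the reduction, with $d$ the least power of two above $\tau$ and $\lambda=1/(12d)$. Then $W(S_\omega\cup Z)\le1/2$. So $S_\omega$ together with the range of $G$ breaks $G$, and the reduction is correct on that set. By safety, replacing it with $S_\omega$ changes the run with probability at most $12dW(Z)+1/16\le1/8$. The language of Lemma \ref{lmm:compute} therefore agrees with $L$ at large lengths.

For the converse, the proof of Theorem \ref{thr:lower} needs only two families of strings to lie in $S$. They are the strings in Lemma \ref{lmm:learn}, for the polynomials of Section \ref{sec:finger}, and the strings in Step 3. Each such string of length $m$ was given an explicit self-delimiting description of at most $\eps m$ bits, with room for a bit naming its family. The description can be decoded in time $2^{m^{O(1)}}$ by computing the tables $Y_t$. Let $G_m$ decode a prefix of its seed in this way, and output $0^m$ if the seed has no such prefix.
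\end{proof}

\section{Discussion}

The exponent $\log n$ has a counterpart in each proof. Bob halves the reduction $O(\log n)$ times and pays a polynomial number of rounds each time. The reduction gains $\Theta(\log n)$ bits from each failed read, and this holds its work to a constant factor over $\log n$ levels of a tree of height $O(\log^2n)$. The reduction asks strings of one length at many levels of adaptivity, which is the behavior excluded in \cite{GV08}.

Three cases remain open. For superlogarithmic errors that are not $\omega(\log^2m)$, our results place the class between $\QD$ and EXP but do not determine it. For generators with seed length $m^\eps$, the upper bound $\QD$ applies, but Theorem \ref{thr:gen} attains it only with linear seed length. Finally, both upper bounds use honesty, and we do not know what very short queries add.

\end{document}
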